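\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ghat}{\widehat{\mathfrak{g}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title{Weyl group symmetry and the spectra of periodic XXZ chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum of the XXZ chain built from a fundamental
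representation of $U_q(\ghat)$, for every simple Lie algebra $\g$ and
every twist of the boundary conditions. This includes the resonant
twists, and in particular the periodic chain. The eigenvalues
correspond to those solutions of the Bethe Ansatz equations whose
iterated screenings have no poles. The weight subspaces in which a
given solution occurs are governed by the strong linkage of Verma
modules. For $0<q<1$ we prove that the periodic homogeneous chain has
simple spectrum on every weight subspace, so that these solutions are
counted exactly by the weight multiplicities. The proofs rest on the
Weyl group action on $q$-characters.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\g$ be a simple Lie algebra and $q\in\C^\times$ a number which is
not a root of unity. A finite-dimensional representation $U$ of the
quantum affine algebra $U_q(\ghat)$ is the space of states of a quantum
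integrable model. Its Hamiltonians are the commuting transfer-matrices
$t_V(z,u)$, where $V$ runs over finite-dimensional representations and
$u$, the {\em twist}, is an element of the Cartan subgroup. For
$\g=sl_2$, $U=(\C^2)^{\otimes N}$ and $u=1$, this is the six-vertex
model, or XXZ chain, with periodic boundary conditions.

Frenkel and Reshetikhin \cite{FR} conjectured that the eigenvalues of
$t_V$ are obtained by substituting into the $q$-character of $V$ the
ratios of certain polynomials $Q_i(z)$. Frenkel and Hernandez
\cite{FH1} proved this when the twist is a formal parameter. They
conjectured that the eigenvalues are then in bijection with the
solutions of the Bethe Ansatz equations on the roots of the $Q_i(z)$.
This is the problem of {\em completeness of the Bethe Ansatz}.

For the periodic chain there are three further difficulties. First,
the twist $u=1$ is {\em resonant}. At such twists the Baxter operators
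may have poles, and so may the difference equations behind the
$QQ$-systems \cite{FH3} and the Weyl group action of \cite{FH2} fail to
be solvable. Second, Bethe roots may escape to zero or infinity, and
the same eigenvalue then appears in several weight subspaces. Third,
the Bethe equations have singular solutions, of which only some give
eigenvalues. Since the homogeneous periodic chain has no free
parameter apart from $q$, none of this can be avoided by a genericity
assumption.

In the present paper we solve the problem for all $\g$ and all twists.
We call a tuple $Q=(Q_i)$ {\em admissible} if no poles are created
when screening operators are applied to it repeatedly (Definition
\ref{adm}). This is a local condition which makes sense at every twist
and can be tested in finitely many steps. Our first main result,
Theorem \ref{main1}, is that the eigenvalues of the transfer-matrices
on simple modules are precisely those given by admissible tuples.

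Our second main result, Theorem \ref{main2}, gives the spectrum on each
weight subspace $U_\mu$ of a homogeneous chain of fundamental
representations. The Weyl group reduces the question to the case in
which $y=uq^{-\mu}$ is dominant (Definition \ref{dom}). Then an
admissible tuple of weight $\mu'$ contributes to $U_\mu$ if and only if
$\mu'$ can be reached from $\mu$ by steps
\begin{equation}\label{link}
\mu\ \longrightarrow\ \mu+k\al,\qquad\text{where}\quad
\al\in\Delta_+,\quad k\in\Z_{>0},\quad (yq^{2\mu})^\al=q_\al^{-2k}.
\end{equation}
This is the strong linkage relation for Verma modules over $U_q(\g)$,
and the resulting degeneracies are bounded below by the composition
multiplicities of Verma modules.

Our third main result, Theorem \ref{main3}, concerns $0<q<1$ and
unitary twists, such as $u=1$. It states that {\em the homogeneous
chain has simple spectrum on each weight subspace, and the number of
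admissible tuples of a dominant weight $\mu$ is exactly
$\dim U_\mu$}.

The Weyl group action on $q$-characters enters twice. It shows that
the Jacobian of the fundamental $q$-characters is a deformed Weyl
denominator (Proposition \ref{jac}), so that the Baxter operators are
regular at all dominant $y$, resonant or not. It also acts on the
spectra. By lengthening the chain, we can make a simple reflection
approximate the flow of a screening operator near any given point, and
this proves that eigenvalues are admissible. For the converse, we use
these flows to construct a holomorphic retraction onto the variety of
spectra of a longer chain. This variety is therefore smooth at the
relevant points, which implies the uniqueness of eigenvectors.

Let us describe the closest earlier work. For $sl_2$ and generic
parameters, completeness was proved by Tarasov and Varchenko
\cite{TV}. For periodic {\em rational} chains of type $A$ it is due to
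Mukhin, Tarasov and Varchenko \cite{MTV}, Tarasov \cite{T}, and
Chernyak, Leurent and Volin \cite{CLV}. Theorem \ref{main3} is a
trigonometric analogue of the main theorem of \cite{MTV} for arbitrary
$\g$. Completeness for other simply-laced rational chains was
conjectured in \cite{ESV,EkV} in terms of extended $Q$-systems. For the
Gaudin model it was proved in all types by Rybnikov \cite{R}.
Coincidences of spectra of the kind \eqref{link} were found for $sl_2$
by Pasquier and Saleur \cite{PS}. Our screening operators are a
truncated form of those of Frenkel and Hernandez \cite{FH4}. Their
flows are a local form of the reproduction procedure of Mukhin and
Varchenko \cite{MV1}, and admissibility is a local counterpart of the
super-fertility of \cite{MV2}. We do not treat roots of unity or the
rational limit $q\to1$.

\medskip

The plan of the paper is the following. Section \ref{transfer} recalls
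transfer-matrices and Baxter polynomials. In Section \ref{admiss} we
define admissible tuples and state the main results. Section \ref{weyl}
concerns the Weyl group action on the spectra. Theorem \ref{main1} is
proved in Sections \ref{necessity} and \ref{sufficiency}, Theorem
\ref{main2} in Section \ref{resonant}, and Theorem \ref{main3} in
Section \ref{periodic}.

\section{Transfer-matrices and Baxter polynomials}\label{transfer}

In this section we fix our notation and recall the results that we
will use.

\subsection{Lie algebra and Weyl group}

Let $(C_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$, $W$ the Weyl
group, $\Delta_+$ the set of positive roots, and $\rho$ their half-sum.
We have $\al_j=\sum_iC_{ij}\omega_i$ and $(\al_i,\al_j)=d_iC_{ij}$ with
relatively prime positive integers $d_i$. For $j\ne i$ put
\[
b_{ij}=-d_iC_{ij},\qquad
S_{ij}=\{-b_{ij}+d_i,\ -b_{ij}+3d_i,\ \ldots,\ b_{ij}-d_i\}.
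\]
The set $S_{ij}$ has $-C_{ij}$ elements, and $b_{ij}=b_{ji}$ equals $0$
or $\max(d_i,d_j)$.

Let $T$ be the Cartan subgroup of the simply-connected group of $\g$.
We write $y^\mu$ for the value of a weight $\mu$ at $y\in T$. Fix a
logarithm of $q$. For a complex weight $\la$ define $q^\la\in T$ by
$(q^\la)^\mu=q^{(\la,\mu)}$; every element of $T$ is of this form. Put
$q_i=q^{d_i}$ and $q_\al=q^{(\al,\al)/2}$.

\begin{defi}\label{dom}
An element $y\in T$ is {\em dominant} if $y^\al\ne q_\al^{2k}$ for all
$\al\in\Delta_+$ and $k\in\Z_{>0}$. It is {\em non-resonant} if
$y^\al\notin q^\Z$ for all $\al\in\Delta_+$.
\end{defi}

Every $W$-orbit in $T$ contains a dominant element. Indeed, extend the
homomorphism $\mu\mapsto\log_qy^\mu$, defined on the weights with
$y^\mu\in q^\Z$, to a real linear functional, and choose a system of
positive roots on which it is non-positive.

\subsection{Transfer-matrices}

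We follow the conventions of \cite{FH1}. In particular,
$\Delta(e_i)=e_i\otimes1+k_i\otimes e_i$ and
$\Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i$. Representations of
$U_q(\ghat)$ are finite-dimensional and of type 1. Their $q$-characters
$\chi_q(V)$ are Laurent polynomials in the variables $Y_{i,a}$, and
\[
A_{i,a}=Y_{i,aq_i^{-1}}Y_{i,aq_i}\prod_{j\ne i}\prod_{e\in S_{ji}}
Y_{j,aq^e}^{-1}.
\]
The simple module with a dominant highest monomial $m$ is denoted by
$L(m)$, its highest weight by $\omega(m)$, and $V_i(a)=L(Y_{i,a})$. We
have $\chi_q(L(m))\in m\,\Z[A_{i,a}^{-1}]$, see \cite{FM}.

The universal $R$-matrix gives a series
$\mc R_{V,U}(z)\in\on{End}(V\otimes U)[[z]]$. Its value at $z=0$ is the
$R$-matrix $\mathsf R$ of $U_q(\g)$. On the tensor product of vectors
of weights $\la$ and $\mu$, the operator $\mathsf R$ acts by
$q^{-(\la,\mu)}$, plus terms raising the first weight and lowering the
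second. If $V$ and $U$ are simple, then $\mc R_{V,U}(z)$ is a scalar
series times a rational function $\overline{\mc R}_{V,U}(z)$, and
$V(z)\otimes U$ is simple for generic $z$ \cite[Chapter 9]{EFK}.

For $u\in T$, the transfer-matrices
\[
t_V(z,u)=\on{Tr}_V\bigl((u\otimes1)\,\mc R_{V,U}(z)\bigr)
\]
commute and define a ring homomorphism on the Grothendieck ring. They
preserve each weight subspace $U_\mu$, where their coefficients
generate the {\em Bethe algebra}. By an {\em eigenvalue} we always mean
a joint eigenvalue of this algebra, and its {\em multiplicity} is the
dimension of the generalized eigenspace. On $U_\mu$ we use the
parameters
\[
y=uq^{-\mu},\qquad v_i=y^{\al_i}.
\]
Thus $t_V(0,u)$ acts on $U_\mu$ as the scalar $\chi_V(y)$, the value of
the ordinary character.

\subsection{Baxter polynomials}

Fix a dominant monomial $m=\prod Y_{i,a}^{m_{i,a}}$, and put $U=L(m)$
and $P_i(z)=\prod_a(1-z/a)^{m_{i,a}}$. A {\em tuple} is a collection
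$Q=(Q_i)_{i\in I}$ of polynomials with constant term $1$. Set
\[
m_Q=m\prod_i\prod_{Q_i(w)=0}A_{i,w}^{-1},\qquad
\mu(Q)=\omega(m)-\sum_i(\deg Q_i)\al_i,
\]
where roots are counted with multiplicities, and
\[
Z_i(z)=P_i(z)\prod_{j\ne i}\prod_{e\in S_{ij}}Q_j(zq^e),\qquad
\Phi_i=\frac{Z_i}{Q_i^+Q_i^-}.
\]
Here and below $f^\pm(z)=f(zq_i^{\pm1})$, the index $i$ being clear
from the context. The order of $\Phi_i$ at $z=a$ is the exponent of
$Y_{i,a}$ in $m_Q$.

Given series $Y_i(z)\in y^{\omega_i}+z\C[[z]]$, we evaluate Laurent
polynomials on them by the rule $Y_{i,a}\mapsto Y_i(za)$. Let $A_i(z)$
be the value of $A_{i,1}$. Since the quantum Cartan matrices are
invertible, there is a unique such collection of series with
$A_i=v_i\Phi_i^+/\Phi_i^-$. It has the form
\begin{equation}\label{Y}
Y_i(z)=y^{\omega_i}\,\Gamma_i(z)\,\frac{Q_i(zq_i^{-1})}{Q_i(zq_i)},
\end{equation}
where $\Gamma_i(z)$ depends only on $m$. We denote by $\Lambda_V(y,Q)$
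the value of $\chi_q(V)$ on \eqref{Y}, and by $\Lambda(y,Q)$ the
collection of these series. It depends only on $y$ and $m_Q$.

\begin{thm}[{\cite[Section 5]{FH1}}]\label{FH}
Let $\mu=\omega(m)-\sum n_i\al_i$. There are commuting operators
$\bQ_i(z)$ on $U_\mu$, polynomial in $z$ of degree at most $n_i$ with
constant term $1$, and with coefficients which are formal power series
in $v=(v_i)$, such that $t_V(z,yq^\mu)=\Lambda_V(y,\bQ)$. At $v=0$, the
multiplicity of a tuple $Q$ as a joint eigenvalue of $\bQ$ equals the
coefficient of $m_Q$ in $\chi_q(U)$ if $\mu(Q)=\mu$, and is zero
otherwise.
\end{thm}

\section{Admissible tuples}\label{admiss}

In this section we introduce the condition which selects the physical
solutions of the Bethe equations, and state our main results.

\subsection{Screening operators}

Fix $\ell\ge0$. Let $\mc L$ be the ring of polynomials in the variables
$p_{i,r}$ ($0\le r\le\ell$) and $x_{i,r}^{\pm1}$
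($-d_i\le r\le\ell+d_i$). Put
\[
\zeta_{i,r}=p_{i,r}\prod_{j\ne i}\prod_{e\in S_{ij}}x_{j,r+e},\qquad
\phi_{i,r}=\frac{\zeta_{i,r}}{x_{i,r-d_i}x_{i,r+d_i}}
\qquad(0\le r\le\ell),
\]
and $\sigma_{i,r}=\phi_{i,r-d_i}+\phi_{i,r-3d_i}+\cdots$, where the
terms with a negative second index are omitted. The {\em screening
operator} $E_i$ is the derivation of $\mc L$ given by
\[
E_i(p_{j,r})=0,\qquad E_i(x_{j,r})=\delta_{ij}\,x_{i,r}\sigma_{i,r}.
\]
An {\em iterated screening} is an element
$F=E_{i_1}\cdots E_{i_k}(x_{j,r})$, $k\ge0$. It is the product of
$x_{j,r}$ and a polynomial in the $\phi_{i,s}$ which is homogeneous for
each $i$ separately. Let $\mc A\subset\mc L$ be the subalgebra
generated by the $p_{i,r}$ and the iterated screenings.

The next lemma is a weak form of the Serre relations, which were proved
for simply-laced $\g$ in \cite{FH4}.

\begin{lem}\label{flow}
Each $E_i$ is locally nilpotent on $\mc A$. The automorphism
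$\tau_{i,t}=\exp(tE_i)$ of $\mc A$ sends $x_{i,r}$ to
$x_{i,r}(1+t\sigma_{i,r})$.
\end{lem}

\begin{proof}
Write $d=d_i$ and $g_r=1+t\sigma_{i,r}$. Let $\tau_t$ be the
substitution $x_{i,r}\mapsto x_{i,r}g_r$. Then
\begin{equation}\label{tele}
t\,\tau_t(\phi_{i,s})=g_{s-d}^{-1}-g_{s+d}^{-1},
\end{equation}
so that $\tau_t(\sigma_{i,r})=\sigma_{i,r}/g_r$. Hence
$\tau_t\tau_{t'}=\tau_{t+t'}$, and $\tau_t=\exp(tE_i)$ as a series in
$t$.

It remains to show that $\on{ad}E_i$ acts nilpotently on $E_j$ for
$j\ne i$. In other words, the derivation $\tau_tE_j\tau_{-t}$ should
send each variable to a polynomial in $t$. This is clear for all
variables except $x_{i,r}$. By \eqref{tele}, the image of $x_{i,r}$ is
\[
-x_{i,r}\,g_r\sum_{s=r-d,\,r-3d,\ldots\ge0}
\bigl(g_{s-d}^{-1}-g_{s+d}^{-1}\bigr)h_s,\qquad
h_s=\sum_{e\in S_{ij}}\tau_t(\sigma_{j,s+e}).
\]
The $h_s$ are polynomials in $t$, and the two extreme denominators are
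$1$ and $g_r$. An intermediate $g_k^{-1}$ occurs in the sum with the
coefficient
\[
h_{k+d}-h_{k-d}
=\tau_t(\sigma_{j,k+b_{ij}}-\sigma_{j,k-b_{ij}})
=\sum_{e\in S_{ji}}\tau_t(\phi_{j,k+e}).
\]
Each $\phi_{j,k+e}$ contains the factor $x_{i,k}$, so this coefficient
is divisible by $g_k$.
\end{proof}

\subsection{Admissibility}

Let $y\in T$ and let $Q$ be a tuple. Choose numbers $\eta_i$ with
$\eta_i^{2d_i}=v_i$, and define a homomorphism $\psi:\mc L\to\C(z)$ by
\[
\psi(x_{i,r})=Q_i(zq^r),\qquad \psi(p_{i,r})=\eta_i^rP_i(zq^r).
\]
Then $\psi(\phi_{i,r})=\eta_i^r\Phi_i(zq^r)$. Truncating the sums
$\sigma_{i,r}$ creates poles at the zeros of
\[
\delta_Q(z)=\prod_i\prod_{-d_i\le r<d_i}Q_i(zq^r).
\]

\begin{defi}\label{adm}
The tuple $Q$ is {\em admissible} (for $m$ and $y$) if, for all $\ell$
and $\eta$ and every iterated screening $F$, the function $\psi(F)$ is
regular at every $a\in\C^\times$ with $\delta_Q(a)\ne0$.
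\end{defi}

Consider a coset of $q^\Z$ in $\C^\times$ which contains a root of $Q$.
A {\em window} for it is a pair $(a,\ell)$ such that all roots of $Q$
in this coset have the form $aq^r$ with $3\le r\le\ell-3$. We call $Q$
{\em reduced} if, for some $\eta$, each such coset has a window
$(a,\ell)$ and a product $\gamma$ of automorphisms $\tau_{i,t}$ such
that all $\psi\gamma(x_{i,r})$ are regular and non-zero at $a$.

\begin{lem}\label{descent}
Let $Q$ be admissible for $m$. There is a factorization of tuples
$Q=Q'Q''$ such that $m'=m_{Q''}$ is dominant and $Q'$ is reduced for
$m'$.
\end{lem}

\begin{proof}
Fix a window $(a,\ell)$. For every $\gamma$, all elements of
$\psi\gamma(\mc A)=\psi(\mc A)$ are regular at $a$. Start with
$\gamma=1$. If some $\psi\gamma(\phi_{i,r})$ has a pole at $a$, then so
does some $\psi\gamma(\sigma_{i,s})$. Replace $\gamma$ by
$\gamma\tau_{i,t}$ with generic $t$. This adds
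$\min(0,\on{ord}_a\psi\gamma(\sigma_{i,r}))$ to the order of
$\psi\gamma(x_{i,r})$. The sum of these orders decreases, and they
remain non-negative. Hence after finitely many steps all
$\psi\gamma(\phi_{i,r})$ are regular at $a$.

Do this for each coset, and let $Q_i''$ vanish at $aq^r$ to the order
$\on{ord}_a\psi\gamma(x_{i,r})$. The exponent of $Y_{i,aq^r}$ in
$m_{Q''}$ is $\on{ord}_a\psi\gamma(\phi_{i,r})\ge0$ for
$0\le r\le\ell$, and no other exponent can be negative. Passing from
$(m,Q)$ to $(m',Q')$ does not change the $\Phi_i$. So it divides
$\psi\gamma(x_{i,r})$ by $Q_i''(zq^r)$, and $Q'$ is reduced.
\end{proof}

We call $m$ {\em minimal} if $m_Q$ is dominant only for $Q=1$. For such
$m$, every admissible tuple is reduced.

\begin{lem}\label{minimal}
The monomial $m=Y_{i,a}^N$ is minimal, and $L(m)=V_i(a)^{\otimes N}$.
\end{lem}

\begin{proof}
Let $Q\ne1$. Among the roots $bq^r$ of the various $Q_j$ in one coset,
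choose one with $r+d_j$ maximal. As $b_{jk}<d_j+d_k$, the factor
$Y_{j,bq^{r+d_j}}^{-1}$ is not cancelled in $m_Q/m$. A root with
$r-d_j$ minimal gives another uncancelled negative factor, with a
different spectral parameter. The monomial $m$ cannot cancel both. So
$m$ is minimal. The $q$-character of $V_i(a)^{\otimes N}$ then has only
one dominant monomial, and this module is simple.
\end{proof}

\subsection{Main results}

In the next two theorems $y$ is fixed, and a weight subspace of weight
$\mu$ is always taken with the twist $yq^\mu$. By Proposition
\ref{sym} below, the assumption that $y$ is dominant involves no loss
of generality.

\begin{thm}\label{main1}
Let $m$ be a dominant monomial and $y$ a dominant element of $T$.

(1) Every eigenvalue on $L(m)_\mu$ equals $\Lambda(y,Q)$ for a unique
tuple $Q$. This tuple is admissible, and $\mu(Q)\ge\mu$.

(2) If $Q$ is reduced, then $\Lambda(y,Q)$ is an eigenvalue on
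$L(m)_{\mu(Q)}$, and its eigenspace is one-dimensional. Consequently,
for every admissible $Q$, the same holds on $L(m')_{\mu(Q)}$, where
$m'$ is given by Lemma \ref{descent}.
\end{thm}

We say that $\mu'$ is {\em linked} to $\mu$ if it is obtained from
$\mu$ by a sequence, possibly empty, of steps \eqref{link}. Write
$y=q^{-2(\nu+\rho)}$. Let $M_\la$ and $L_\la$ be the Verma module and
the simple module over $U_q(\g)$ with highest weight $\la$.

\begin{thm}\label{main2}
Let $m$ be minimal and $y$ dominant. The eigenvalues on $L(m)_\mu$ are
exactly the $\Lambda(y,Q)$, where $Q$ is admissible and $\mu(Q)$ is
linked to $\mu$. The multiplicity of $\Lambda(y,Q)$ in $L(m)_\mu$ is at
least $[M_{\nu-\mu}:L_{\nu-\mu(Q)}]$ times its multiplicity in
$L(m)_{\mu(Q)}$.
\end{thm}

\begin{thm}\label{main3}
Let $0<q<1$ and $U=V_i(a)^{\otimes N}$. Let $u$ belong to the maximal
compact subgroup of $T$, for instance $u=1$. Then the transfer-matrices
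are diagonalizable and have simple joint spectrum on every $U_\mu$. If
$\mu$ is a dominant weight, then there are exactly $\dim U_\mu$ tuples
$Q$ with $\mu(Q)=\mu$ which are admissible for $y=uq^{-\mu}$, and the
$\Lambda(y,Q)$ are the eigenvalues on $U_\mu$.
\end{thm}

\begin{example}
Let $\g=sl_2$, $P=(1-z)^N$ with $N\ge4$, and $Q=(1-zq)(1-z/q)$. This is
a singular solution: after clearing denominators, the Bethe equations
hold for every twist. The only iterated screenings are $x_r$ and
$E(x_r)$. So $Q$ is admissible if and only if
$\Phi(zq^{-2})+v^2\Phi(zq^2)$ is regular at $z=1$, that is,
$v^2=(-1)^Nq^{8-2N}$. For the periodic chain $v=q^{4-N}$, so $Q$ gives
an eigenvalue exactly when $N$ is even. This agrees with what is known
in the rational case \cite{NW}.
\end{example}

\begin{rem}
(i) For dominant $y$, the proof of Lemma \ref{descent} is a test for
admissibility which takes at most $\sum_i\deg Q_i+1$ steps. If no
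$\psi\gamma(x_{i,r})$ acquires a pole, the procedure yields a reduced
tuple $Q'$. It is admissible for $m'$ by Theorem \ref{main1}, and then
$Q$ is admissible for $m$.

(ii) If $m$ is not minimal, we do not decide which of the non-reduced
admissible tuples occur in $L(m)$ itself.\qed
\end{rem}

\section{The Weyl group action on the spectra}\label{weyl}

In this section we locate the poles of the Baxter operators and show
that the Weyl group permutes their eigenvalues.

\subsection{A denominator formula}

Let $y$ be non-resonant and $Y_j(z)\in y^{\omega_j}+z\C[[z]]$. The
simple reflection $\Theta_i$ of \cite{FH2} fixes $Y_j$ for $j\ne i$ and
replaces $Y_i(z)$ by
\begin{equation}\label{Theta}
Y_i(z)A_i(zq_i^{-1})^{-1}
\frac{\Sigma(zq_i^{-3})}{\Sigma(zq_i^{-1})},\qquad\text{where}\quad
\Sigma(z)=1+A_i(z)^{-1}\Sigma(zq_i^{-2}).
\end{equation}
The equation for $\Sigma$ has a unique solution in $\C[[z]]$, and the
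new series have constant terms $(s_iy)^{\omega_j}$. The values of all
$q$-characters are unchanged. This is \cite[Theorem 5.1]{FH2}; the
proof of invariance given there uses only the difference equation, so
it applies to power series in $z$.

For $k>0$, let $J_k(y)$ be the matrix of derivatives of the
coefficients of $z^k$ in $\chi_q(V_i(1))$ with respect to the
coefficients of $z^k$ in $\log Y_j(z)$. It depends only on $y$.

\begin{prop}\label{jac}
$\displaystyle\det J_k(y)=y^\rho\prod_{\al\in\Delta_+}
\bigl(1-q_\al^{2k}y^{-\al}\bigr)$.
\end{prop}

\begin{proof}
Put $s=y^{-\al_i}$ and $p=q_i^{-k}$. Linearize \eqref{Theta} at the
constant series, and consider the coefficients of $z^k$. We find
$d\log\Sigma=-s\,d\log A_i/(1-sp^2)$, and hence
\[
d\log\Theta_i(Y_i)=d\log Y_i-\frac{p(1-s)}{1-sp^2}\,d\log A_i .
\]
The coefficient of $d\log Y_i$ in $d\log A_i$ is $p+p^{-1}$. So the
invariance of $q$-characters gives
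\[
\det J_k(y)=\frac{s-p^2}{1-sp^2}\,\det J_k(s_iy).
\]
The product in the statement obeys the same rule. Thus the quotient
$f$ of $\det J_k$ by this product is $W$-invariant. A polar component
of $f$ would lie in a hypersurface $y^\al=q_\al^{2k}$. Its image under
$s_\al$ would lie in $y^\al=q_\al^{-2k}$, which contains no polar
component. So $f$ is an invariant Laurent polynomial. It is also a
series in the $y^{-\al_i}$ with constant term $1$, whence $f=1$.
\end{proof}

We can now solve the equations $\chi_q(V_i(1))=t_{V_i(1)}$ for the
series $Y_j(z)$, order by order in $z$, and recover $\bQ$ from
\eqref{Y}. After dividing the $i$th equation by $y^{w_0\omega_i}$, all
coefficients are polynomial in $v$, and the determinant at the $k$th
step becomes $\prod_{\al\in\Delta_+}(y^\al-q_\al^{2k})$. We obtain the
following.

\begin{cor}\label{regular}
The operators $\bQ_i(z)$ of Theorem \ref{FH} are regular functions of
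$v$ on
\[
\Omega_n=\{v\in\C^I\mid y^\al\ne q_\al^{2k}\text{ for }\al\in\Delta_+,\
1\le k\le\max n_i\}.
\]
If $y$ is dominant, then their coefficients generate the Bethe algebra
of $U_\mu$, and a tuple $Q$ is determined by $\Lambda(y,Q)$.
\end{cor}

\subsection{Verma modules}

Let $X$ be a module in the category $\mc O$ of $U_q(\g)$, graded by
complex weights. Denote by $\Sing_\nu(X)=\on{Hom}(M_\nu,U\otimes X)$
the space of singular vectors of weight $\nu$ in $U\otimes X$. For the
dual Verma module $M_\la^\vee$, taking the coefficient of its highest
vector gives an isomorphism $\Sing_\nu(M_\la^\vee)\simeq U_{\nu-\la}$.

The following construction is a version of the quantum group invariant
closed chain of Karowski and Zapletal \cite{KZ}.

\begin{lem}\label{verma}
For each $V$ there is a series of operators on $\Sing_\nu(X)$, natural
in $X$, which for $X=M_\la^\vee$ is the transfer-matrix $t_V$ on
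$U_{\nu-\la}$ with $y=q^{-2(\nu+\rho)}$.
\end{lem}

\begin{proof}
The operators $\mathsf R_{U\otimes X,V}$, $\mc R_{V,U}(z)$ and
$\mathsf R_{V,X}$, followed by the permutations of factors, give
homomorphisms of $U_q(\g)$-modules
\[
U\otimes X\otimes V\to V\otimes U\otimes X\to U\otimes V\otimes X\to
U\otimes X\otimes V .
\]
The quantum trace $\on{Tr}_V(q^{-2\rho}\,\cdot\,)$ of their composition
is an endomorphism of $U\otimes X$, natural in $X$. Apply it to a
singular vector of weight $\nu$, and take the coefficient of the
highest vector of $X=M_\la^\vee$. Then the first and the third operator
reduce to $q^{-\nu}$ and $q^{-\la}$ acting on $V$. We obtain
$t_V(z,u)$ with $u=q^{-\la-\nu-2\rho}=yq^{\nu-\la}$.
\end{proof}

\begin{prop}\label{sym}
For $w\in W$ and $u\in T$, the eigenvalues on $U_\mu$ at the twist $u$
and on $U_{w\mu}$ at the twist $wu$ coincide, with multiplicities.
\end{prop}

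\begin{proof}
We use the dynamical Weyl group \cite{EV}. Let $w=s_i$, let $\la$ be an
integral weight far inside the dominant chamber, and let
$\nu=\la+\mu$. In the degrees which contribute to the spaces of
singular vectors below, $M_\la$ and $M_{s_i\cdot\la}$ agree with their
duals. The element $f_i$ acts injectively on $U\otimes M_\la$, and
locally nilpotently on $U\otimes(M_\la/M_{s_i\cdot\la})$. Therefore
restriction to $M_{s_i\cdot\nu}\subset M_\nu$ is an injective map
\[
U_\mu\simeq\Sing_\nu(M_\la)\longrightarrow
\Sing_{s_i\cdot\nu}(M_{s_i\cdot\la})\simeq U_{s_i\mu}.
\]
It is bijective since the dimensions agree, and it intertwines the
operators of Lemma \ref{verma}. This proves the assertion for a Zariski
dense set of twists. Being an equality of characteristic polynomials,
it then holds for all twists.
\end{proof}

\subsection{The spectral variety}

We now lengthen the chain. For $D\in\Z_{\ge0}^I$ put
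\[
U(c)=U\otimes\bigotimes_{i\in I}\bigotimes_{s=1}^{D_i}V_i(c_{i,s}^{-1}),
\qquad R_i(z)=\prod_s(1-c_{i,s}z).
\]
This module is simple for generic $c$. Passing from $U$ to $U(c)$
replaces $P_i$ by $P_iR_i$. We keep the notation $Z_i$, $\Phi_i$ for
the functions built from $P$ alone.

Consider the weight subspace of $U(c)$ which lies $\sum n_i\al_i$ below
the highest weight. The coefficients of the transfer-matrices are
polynomial in $c$. By the construction preceding Corollary
\ref{regular}, so are the operators $\bQ$. Thus we may allow
$c_{i,s}=0$. The $R$-matrix of this factor then becomes $\mathsf R$,
so all our operators are block triangular, weakly lowering the weight
of this factor. On the block where this weight is
$\omega_i-\sum k_j\al_j$, they are the operators of the chain without
this factor, with the same $y$ and with $n$ replaced by $n-k$.

\begin{defi}
The {\em spectral variety} $\mc S_{n,D}$ is the set of triples
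$(v,R,Q)$, where $v\in\Omega_n$, $R$ is a tuple with
$\deg R_i\le D_i$, and $Q$ is a joint eigenvalue of the corresponding
operators $\bQ$.
\end{defi}

In the coordinates $(v,c,Q)$ this is the support of a module which is
free of finite rank over the functions of $(v,c)$. Hence we have the
first of the following properties. The second follows from the
triangularity.

\begin{itemize}
\item[(S1)] Every irreducible component of $\mc S_{n,D}$ is finite and
surjective over the space of pairs $(v,R)$. In particular, the points
with non-resonant $y$ are dense.
\item[(S2)] $\mc S_{n,D}\subset\mc S_{n,D'}$ for $D\le D'$. Conversely,
a point $(v,R,Q)$ of $\mc S_{n,D}$ lies in $\mc S_{n',\deg R}$ for some
$n'\le n$.
\end{itemize}

\begin{prop}\label{QQ}
Let $(v,R,Q)\in\mc S_{n,D}$, with $y$ non-resonant. Let $G\in\C[[z]]$
be the solution of
\begin{equation}\label{G}
v_iG^+-G^-=R_i\Phi_i.
\end{equation}
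Then $Q_iG$ is a polynomial. Replacing $y$ by $s_iy$ and $Q_i$ by
$Q_iG/G(0)$ gives a point of $\mc S_{n',D}$ for some $n'$.
\end{prop}

\begin{proof}
By (S2) we may assume that $D=\deg R$. The solution of the difference
equation in \eqref{Theta} is
$\Sigma(z)=v_iG(zq_i^2)/(R_i\Phi_i)(zq_i)$. So $\Theta_i$ multiplies
$Y_i$ by $v_i^{-1}G^-/G^+$, which is the stated replacement in
\eqref{Y}. It does not change the eigenvalue. Proposition \ref{sym},
whose proof applies to $U(c)$, shows that this eigenvalue also occurs
for $s_iy$. There it is given by a tuple of polynomials, and the series
$Y_j$ are unique by Proposition \ref{jac}.
\end{proof}

\section{Eigenvalues are admissible}\label{necessity}

In this section we prove part (1) of Theorem \ref{main1}. We first show
that membership in the spectral variety depends only on the polar parts
of the functions $R_i\Phi_i$.

\begin{lem}\label{local}
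Let $(v,R,Q)\in\mc S_{n,D}$, with $y$ non-resonant, and let
$h\in z\C[z]$. If $D_i\ge2n_i+\deg h$, then replacing $R_i$ by
$R_i+hQ_i^+Q_i^-$ gives a point of $\mc S_{n,D}$.
\end{lem}

\begin{proof}
Fix a large $K$. We work over the open subset of $\Omega_n$ where
$v_j\ne q_j^{-2k}$ for all $j$ and $0\le k\le K$. It contains $0$. Let
$\mc B$ be the set of triples $(v,R,Q)$ with $\deg R\le D$ and
$\deg Q\le n$ for which there are polynomials $\widetilde Q_j$ of
degree at most $K$ satisfying
\[
v_j\widetilde Q_j^+Q_j^--\widetilde Q_j^-Q_j^+=R_jZ_j,\qquad j\in I.
\]
The coefficients of $\widetilde Q_j$ are determined recursively, so
$\mc B$ is a closed subvariety. It contains $\mc S_{n,D}$, by
Proposition \ref{QQ} and (S1).

The fibers of $\mc B$ over the points $(0,R)$ are finite. Indeed, there
$Q_j^+$ divides $R_jZ_j$. So if $w$ is a root of $Q_j$, then either
$wq_j^{-1}$ is a root of $P_jR_j$, or $w'=wq_j^{-1}q^e$ is a root of
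some $Q_k$, with $e\in S_{jk}$. In the second case
$w'q_k^{-1}=wq_j^{-1}q^{e-d_k}$, and $e<d_k$. Hence this process never
returns to a root. It reaches a root of $PR$ in at most $\sum n_j$
steps, which leaves finitely many possibilities for $w$.

By (S1), each component of $\mc S_{n,D}$ meets such a fiber. At a point
of the intersection, its dimension is at least that of $\mc B$.
Therefore it is a component of $\mc B$.

The transformations $R_i\mapsto R_i+thQ_i^+Q_i^-$, $t\in\C$, preserve
$\mc B$. Indeed, we can add $tQ_iH$ to $\widetilde Q_i$, where $H$ is
the polynomial with $v_iH^+-H^-=hZ_i$. These transformations form a
connected group, so they preserve each component of $\mc B$.
\end{proof}

\begin{prop}\label{nec}
Let $(v,R,Q)\in\mc S_{n,D}$, with all $v_i\ne0$. Then $Q$ is
admissible, with $P$ replaced by $PR$.
\end{prop}

\begin{proof}
The regularity of $\psi(F)$ away from the zeros of $\delta_Q$ passes to
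limits, by uniform convergence on small circles. So by (S1) it suffices
to consider non-resonant $y$.

Call an iterated screening $F$ {\em good} if $\psi(F)$ has this
property at all non-resonant points of all the varieties
$\mc S_{n,D}$, for all $\eta$. The $x_{j,r}$ are good. We will show
that if $F$ is good, then so is $E_i(F)$. Fix a non-resonant point and
$a\in\C^\times$ with $\delta_Q(a)\ne0$. By Lemma \ref{flow},
$\psi\tau_{i,t}(F)$ is a polynomial in $t$ with linear coefficient
$\psi(E_iF)$. So it is enough to show that it is regular at $a$ for
generic $t$.

Write $d=d_i$. Let $G$ be the solution of \eqref{G}; it is rational,
with poles only at the roots of $Q_i$. For $-d\le r\le\ell+d$ put
\[
\varepsilon_r(z)=1+t\psi(\sigma_{i,r})-t\eta_i^{r+d}G(zq^r).
\]
Equation \eqref{G} gives $\varepsilon_{r+d}=\varepsilon_{r-d}$. We
extend $\varepsilon_r$ to all $r\in\Z$ by periodicity. These functions
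are regular at $a$, because for $-d\le r<d$ we have $\sigma_{i,r}=0$
and $Q_i(aq^r)\ne0$.

Take a large $K$. By interpolation, there is a polynomial $H$ with
$H(0)=0$ such that
\[
t\eta_i^{r+d}H(zq^r)\equiv\varepsilon_r(z)\mod(z-a)^K\qquad(|r|\le K),
\]
and which vanishes to order $K$ at $wq_i^{\pm1}$ for every root
$w\notin aq^\Z$ of $Z_i$. By periodicity, $v_iH^+-H^-$ vanishes to
order $K$ at the points $aq^r$, $0\le r\le\ell$, and at all roots of
$Z_i$. So it equals $hZ_i$ with $h\in z\C[z]$.

Enlarge $D$ using (S2), and replace $R_i$ by $R_i'=R_i+hQ_i^+Q_i^-$
using Lemma \ref{local}. This replaces $G$ by $G'=G+H$. Then apply
Proposition \ref{QQ}. We obtain a point of a spectral variety with the
parameter $s_iy$ and a tuple $Q'$, where $Q_i'$ is proportional to
$Q_iG'$. Let $\psi'$ be its homomorphism, defined using
$\eta_j'=\eta_j\eta_i^{-C_{ji}}$. The functions
$g_r=t\eta_i^{r+d}G'(zq^r)$ satisfy
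\begin{equation}\label{approx}
g_r\equiv1+t\psi(\sigma_{i,r})\mod(z-a)^K .
\end{equation}
In particular $\delta_{Q'}(a)\ne0$, and so $\psi'(F)$ is regular at
$a$.

Let $\psi''$ be obtained from $\psi$ by replacing $R_i$ with $R_i'$ and
multiplying $\psi(x_{i,r})$ by $g_r$. By our choice of $\eta'$, the
ratio $\psi''(\phi_{j,r})/\psi'(\phi_{j,r})$ is a constant depending
only on $j$. By the homogeneity of $F$, the function $\psi''(F)$ is a
constant multiple of $\psi'(F)$, so it is regular at $a$. By
\eqref{approx} and the choice of $h$, the values of $\psi''$ on the
variables tend $(z-a)$-adically to those of $\psi\tau_{i,t}$ as
$K\to\infty$. Hence $\psi\tau_{i,t}(F)$ is regular at $a$.
\end{proof}

Part (1) of Theorem \ref{main1} follows from Corollary \ref{regular}
and Proposition \ref{nec} with $D=0$.

\section{Admissible tuples are eigenvalues}\label{sufficiency}

In this section we prove part (2) of Theorem \ref{main1}. We fix $n$,
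take $D=2n$, and write $\mc S=\mc S_{n,2n}$.

\subsection{Generic Bethe roots}

Call a tuple $Q$ of degree $n$ {\em generic} if each root $w$ of $Q_i$
is simple and satisfies $Q_i(wq_i^{\pm2})\ne0$ and
$Z_i(wq_i^{\pm1})\ne0$. Let $\mc G$ be the set of triples $(v,R,Q)$,
with $v\in\Omega_n$, $\deg R\le2n$ and $Q$ generic, which satisfy the
Bethe equations
\begin{equation}\label{bethe}
v_i\frac{(R_iZ_i)(wq_i)}{Q_i(wq_i^2)}
+\frac{(R_iZ_i)(wq_i^{-1})}{Q_i(wq_i^{-2})}=0\qquad\text{whenever }
Q_i(w)=0 .
\end{equation}
They say that $v_i(R_i\Phi_i)^++(R_i\Phi_i)^-$ is regular at $w$.

\begin{lem}\label{generic}
The closure $\overline{\mc G}$ is an irreducible component of $\mc S$.
Its generic point is a joint eigenvalue of $\bQ$ of multiplicity one.
\end{lem}

\begin{proof}
The $2n_i$ values $R_i(wq_i^{\pm1})$ are affine coordinates on the
space of the polynomials $R_i$, and \eqref{bethe} determines half of
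them. So $\mc G$ is an affine bundle over the space of pairs $(v,Q)$.
It is irreducible of dimension $|I|+2\sum n_i=\dim\mc S$.

Take $v=0$ and a generic $R$. Choose $n_i$ roots $b$ of $R_i$, and let
$Q_i$ have the roots $bq_i$. This tuple is generic. By Theorem
\ref{FH}, it is a joint eigenvalue of multiplicity one. Near this point
$\mc S$ is a graph over the space of pairs $(v,R)$. Its points satisfy
\eqref{bethe}, by continuity and Proposition \ref{QQ}, since
\eqref{G} gives
\[
v_i(R_i\Phi_i)^++(R_i\Phi_i)^-=v_i^2G(zq_i^2)-G(zq_i^{-2}).
\]
Thus $\mc G$ and $\mc S$ have a non-empty open subset in common.
\end{proof}

\subsection{A retraction}

\begin{prop}\label{smooth}
Let $y$ be dominant and let $Q$ be a reduced tuple of degree $n$. Then
$\xi_0=(v,1,Q)$ is a smooth point of $\mc S$, and it lies in
$\overline{\mc G}$.
\end{prop}

\begin{proof}
For each coset containing a root of $Q$, fix $(a,\ell)$ and $\gamma$ as
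in the definition of a reduced tuple. Choose a small closed disc $B$
centered at $a$. We require that the $\psi\gamma(x_{i,r})$ have no
zeros or poles on $B$, and that the discs $q^rB$, $-3\le r\le\ell+3$,
of all cosets be disjoint and avoid $0$. The constructions below are
carried out for all cosets at once.

Let $\xi$ run over a small neighborhood $\mc N$ of $\xi_0$ in the
manifold of all triples $(v,R,Q)$ with $\deg R\le2n$ and
$\deg Q\le n$. Let $\psi_\xi$ be the corresponding homomorphism, with
$PR$ in place of $P$. The functions $\psi_\xi\gamma(x_{i,r})$ are
holomorphic near $\partial B$. Define $\psi_\xi^0(x_{i,r})$ by
discarding the negative powers of $z-a$ from their Laurent expansions
there, and put $\psi_\xi^0(p_{i,r})=\psi_\xi(p_{i,r})$. Since
$\psi^0_{\xi_0}=\psi\gamma$, the $\psi_\xi^0(x_{i,r})$ have no zeros on
$B$. Therefore
\[
\theta=\psi^0_\xi\circ\gamma^{-1}
\]
is a homomorphism from $\mc A$ to the functions holomorphic near $B$.
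It is close to $\psi$.

We associate a triple with $\theta$. Let the roots of $Q_i^1$ be the
numbers $zq^r$, where $z\in B$ is a zero of $\theta(x_{i,r})$. By
Rouch\'e's theorem, $Q^1$ has degree $n$. The ratios
$\theta(x_{i,r})/Q_i^1(zq^r)$ are invertible on $B$. So if $\Phi_i^1$
is built from $P$ and $Q^1$, then
\[
\theta(\phi_{i,r})=\eta_i^r\,(\widehat R_i\Phi_i^1)(zq^r)
\]
for a function $\widehat R_i$ holomorphic on the discs $q^rB$,
$0\le r\le\ell$. Let $R_i^1$ be the polynomial of degree at most $2n_i$
with $R_i^1(0)=1$ and $R_i^1\equiv\widehat R_i$ modulo
$(Q_i^1)^+(Q_i^1)^-$. Put
\[
\kappa(\xi)=(v,R^1,Q^1).
\]
All these operations are given by contour integrals, so $\kappa$ is
holomorphic. If $\xi=\xi_0$ or $\xi\in\mc S$, then the
$\psi_\xi\gamma(x_{i,r})$ are holomorphic on $B$; in the second case
this is Proposition \ref{nec}. Then $\theta=\psi_\xi$ and
$\kappa(\xi)=\xi$.

We claim that $\kappa(\mc N)\subset\overline{\mc G}$. Call a
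homomorphism $\theta$ as above {\em separated} if the zeros of each
$\theta(x_{i,r})$ in $B$ are simple and are not zeros of
$\theta(x_{i,r\pm2d_i})$, of any $\theta(p_{j,s})$, or of any
$\theta(x_{j,s})$ with $j\ne i$. The homomorphism $\psi_\xi^0$ is
separated, as there are no zeros at all.

If $\theta$ is separated, then so is $\theta\tau_{i,t}$ for all but
finitely many $t$. To see this, put $d=d_i$, $X_r=\theta(x_{i,r})$ and
$\widetilde X_r=\theta(E_ix_{i,r})$. Then
$\theta\tau_{i,t}(x_{i,r})=X_r+t\widetilde X_r$, and
\begin{equation}\label{wr}
\widetilde X_{r+d}X_{r-d}-\widetilde X_{r-d}X_{r+d}=\theta(\zeta_{i,r}).
\end{equation}
For $r<d$ the function $X_r$ is unchanged throughout the construction
and has no zeros. For $r\ge d$, \eqref{wr} shows that $X_r$ and
$\widetilde X_r$ have no common zero. So for generic $t$, the zeros of
$X_r+t\widetilde X_r$ are simple and avoid any given finite set.
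Moreover, \eqref{wr} remains valid with $X+t\widetilde X$ in place of
$X$. Hence a common zero of two consecutive functions would be a zero
of $\theta(\zeta_{i,r})$, which has been avoided.

Thus an arbitrarily small change of the parameters $t$ in $\gamma^{-1}$
makes $\theta$ separated, and then $Q^1$ is generic. At a zero of
$X_r$, the functions
$\theta(\sigma_{i,r\pm2d})=\widetilde X_{r\pm2d}/X_{r\pm2d}$ are
regular. So is their difference
$\theta(\phi_{i,r+d}+\phi_{i,r-d})$. This is equation \eqref{bethe} for
$\widehat R_i$, and hence for $R_i^1$. The claim follows.

Consequently $\xi_0=\kappa(\xi_0)\in\overline{\mc G}\subset\mc S$, and
near $\xi_0$ the map $\kappa$ is a holomorphic retraction of $\mc N$
onto $\mc S$. The image of a holomorphic retraction is a submanifold
\cite{Ca}.
\end{proof}

\subsection{Uniqueness of the eigenvector}

Let $Q$ be as in Proposition \ref{smooth}, and let $\mu=\mu(Q)$. At
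$c=0$, the diagonal block of $\bQ$ in which all added factors are in
their highest weight is $U_\mu$. On every other block some $\bQ_i$ has
degree less than $n_i$. So $Q$ occurs only in the block $U_\mu$. In
particular, $\Lambda(y,Q)$ is an eigenvalue on $U_\mu$.

For parameters near $(v,c=0)$, let $\mc E$ be the sum of the
generalized eigenspaces of $\bQ$ with eigenvalues near $Q$. This is a
holomorphic vector bundle. Let $\pi$ be the projection to the block
$U_\mu$. At $c=0$ it identifies the fiber of $\mc E$ with the
generalized eigenspace of $Q$ in $U_\mu$, compatibly with $\bQ$. So
$\pi$ is injective on the nearby fibers, and we can transport $\bQ$ to
the subbundle $\pi(\mc E)$ of the trivial bundle with fiber $U_\mu$.

For generic $c$, the tensor product of the added factors is simple. A
permutation of the $c_{i,s}$ with the same $i$ replaces it by an
isomorphic module. The isomorphism which fixes the highest vector
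commutes with $\bQ$ and with $\pi$. Hence $\pi(\mc E)$ and the
operators on it are symmetric in the $c_{i,s}$, and so they depend
holomorphically on $(v,R)$.

Let $\mc F$ be the module of germs of sections of $\pi(\mc E)$ at
$(v,R=1)$. It is free over the local ring $\mc O_0$ of the space of
pairs $(v,R)$. By Lemma \ref{generic} and Proposition \ref{smooth},
$\bQ$ has simple spectrum on its generic fiber. So the ideal of $\mc S$
annihilates $\mc F$, and $\mc F$ is a module of rank one over the local
ring $\mc O_1$ of $\mc S$ at $\xi_0$. The ring $\mc O_1$ is regular,
and the depth of $\mc F$ is $\dim\mc O_0=\dim\mc O_1$. By the
Auslander--Buchsbaum formula, $\mc F\simeq\mc O_1$.

The generalized eigenspace of $Q$ in $U_\mu$ is therefore the regular
representation of $\mc O_1/\mathfrak m_0\mc O_1$, where
$\mathfrak m_0$ is the maximal ideal of $\mc O_0$. This algebra is a
complete intersection, so its socle is one-dimensional. By Corollary
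\ref{regular}, the socle is the eigenspace of $\Lambda(y,Q)$. Together
with Lemma \ref{descent}, this completes the proof of Theorem
\ref{main1}.

\section{Resonant twists}\label{resonant}

In this section we prove Theorem \ref{main2}. We assume that $m$ is
minimal. For $\mu=\omega(m)-\sum n_i\al_i$, let $\mc S_\mu$ be the
variety of pairs $(y,Q)$ with $y\in T$ and $(v,1,Q)\in\mc S_{n,0}$. By
(S1) and Theorem \ref{FH}, we have $\mu(Q)=\mu$ on a dense open subset
of $\mc S_\mu$.

\subsection{Roots at infinity}

\begin{lem}\label{infty}
If $(y,Q)\in\mc S_\mu$, then $yq^{2\mu(Q)}$ is $W$-conjugate to
$yq^{2\mu}$.
\end{lem}

\begin{proof}
Let $V=V_i(1)$. As $z\to\infty$, we have
$A_j(z)\to(yq^{2\mu(Q)})^{\al_j}$. So the rational function
$\Lambda_V(y,Q)/\Gamma_i(z)$ tends to
\[
q^{-2(\omega(m),\omega_i)}\,\chi_V(yq^{2\mu(Q)}).
\]
By the rationality of the $R$-matrix, these functions have a common
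denominator on $\mc S_\mu$, and numerators of bounded degree. Hence the
limit is a continuous function on $\mc S_\mu$. It follows that
$\chi_V(yq^{2\mu(Q)})=\chi_V(yq^{2\mu})$. These characters generate
$\C[T]^W$.
\end{proof}

\begin{prop}\label{linked}
If $(y,Q)\in\mc S_\mu$ and $y$ is dominant, then $\mu(Q)$ is linked to
$\mu$.
\end{prop}

\begin{proof}
We use induction on $\sum n_i$. Suppose that $\deg Q_j<n_j$ for some
$j$. Consider the locus in $\mc S_\mu$ where the coefficient of
$z^{n_j}$ in the $j$th polynomial vanishes, and let $\mc Z$ be one of
its components through $(y,Q)$. By (S1), the image of $\mc Z$ in $T$
has codimension one. At the generic point of $\mc Z$ the tuple has
weight $\mu+\beta$, where $\beta>0$.

By Lemma \ref{infty}, there is $w\in W$ such that
$w(y'q^{2\mu})=y'q^{2\mu+2\beta}$ for all $y'$ in this image. Thus
$w\ne1$ fixes a subgroup of $T$ of codimension one, so $w=s_\al$ with
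$\al\in\Delta_+$. The equation becomes
\[
\al^\vee\bigl((y'q^{2\mu})^{-\al}\bigr)=q^{2\beta}.
\]
Since $q$ is not a root of unity, $\beta=k\al$ with $k\in\Z_{>0}$. As
the coroot $\al^\vee:\C^\times\to T$ is injective,
$(y'q^{2\mu})^\al=q_\al^{-2k}$. Taking $y'=y$, we see that
$\mu\to\mu+\beta$ is a step \eqref{link}.

Since $y$ is dominant, the points of $\mc Z$ with dominant $y'$ are
dense. By Theorem \ref{main1} and the minimality of $m$, those of
weight $\mu+\beta$ belong to $\mc S_{\mu+\beta}$. Passing to the limit,
we get $(y,Q)\in\mc S_{\mu+\beta}$, and the induction hypothesis
applies.
\end{proof}

\subsection{Strong linkage}

It remains to prove the converse statement and the bound on
multiplicities. We use the strong linkage principle for $U_q(\g)$. It
states that $[M_\la:L_{\la'}]\ne0$ if and only if $\la'$ is obtained
from $\la$ by steps
\begin{equation}\label{bgg}
\la\longrightarrow\la-k\al,\qquad\al\in\Delta_+,\quad k\in\Z_{>0},\quad
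q^{2(\la+\rho,\al)}=q_\al^{2k}.
\end{equation}
This follows from the determinant formula \cite[Proposition 1.9]{DK} by
the argument of \cite{KK}. For $\la=\nu-\mu$ we have
$yq^{2\mu}=q^{-2(\la+\rho)}$, so \eqref{bgg} is the same as
\eqref{link}.

Dominance of $y$ says precisely that no step \eqref{bgg} ends at $\nu$.
So $L_\nu$ is not a constituent of any other Verma module. Since
$\on{Ext}^1(M_\nu,L_\la)$ is a quotient of
$\on{Hom}(M_\nu,M_\la^\vee/L_\la)$, it vanishes for all $\la$. Hence
the functor $\Sing_\nu$ is exact. By Lemma \ref{verma}, in the
Grothendieck group of modules over the transfer-matrices we have
\begin{equation}\label{filtr}
[U_\mu]=\sum_{\mu'}\,[M_{\nu-\mu}:L_{\nu-\mu'}]\,[U'_{\mu'}],
\qquad\text{where}\quad
U'_{\mu'}=\Sing_\nu(L_{\nu-\mu'})\subset U_{\mu'}.
\end{equation}

Let $Q$ be admissible. By Theorem \ref{main1}, $\Lambda(y,Q)$ occurs in
$U_{\mu(Q)}$ and in no $U_{\mu'}$ with $\mu'>\mu(Q)$. Formula
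\eqref{filtr} for the weight $\mu(Q)$ shows that it has the same
multiplicity in $U'_{\mu(Q)}$ as in $U_{\mu(Q)}$. Formula \eqref{filtr}
for the weight $\mu$ now gives the required bound, which is positive
when $\mu(Q)$ is linked to $\mu$. This proves Theorem \ref{main2}.

\section{The periodic chain}\label{periodic}

In this section we prove Theorem \ref{main3}, and we keep its
assumptions.

\begin{lem}\label{herm}
The Bethe algebra of $U_\mu$ is diagonalizable.
\end{lem}

\begin{proof}
The formulas $k_j^*=k_j$, $e_j^*=q_jk_jf_j$, where $j\in I\cup\{0\}$,
make $U_q(\ghat)$ a Hopf $*$-algebra. Each fundamental representation
is unitary for a suitable spectral parameter. Indeed, it has a global
basis \cite{Ka} and a contravariant form whose Gram matrix lies in
$1+q\,\on{Mat}(\Z[q])$, see \cite[Section 4]{N} and
\cite[Section 4]{BN}. For $0<q<1$ the specialization remains simple,
because the dimensions of the fundamental representations do not depend
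on $q$ \cite{FM}. So the form is non-degenerate on this interval, and
therefore positive definite. Multiplying it by $q^{(\la,\la)}$ on the
subspace of weight $\la$ gives the required Hermitian form.

Changing $a$ only rescales $z$, so we may assume that $U$ is unitary.
It is simple by Lemma \ref{minimal}. Let $V$ be a unitary fundamental
representation. For generic $z$ on the unit circle, the modules
$V(z)\otimes U$ and $U\otimes V(z)$ are simple and unitary. By Schur's
lemma, the adjoint of $\overline{\mc R}_{V,U}(z)$ is proportional to
its inverse. The partial transpose of this inverse in $V$ is
proportional to $\overline{\mc R}_{V^*,U}(z)$, because
$(S\otimes1)\mc R=\mc R^{-1}$. Since $u$ is unitary, the adjoint of
$\on{Tr}_V(u\overline{\mc R}_{V,U}(z))$ is proportional to
$\on{Tr}_{V^*}(u\overline{\mc R}_{V^*,U}(z))$.

The operators $\on{Tr}_V(u\overline{\mc R}_{V,U}(z))$ generate the
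Bethe algebra. So this commutative algebra is closed under taking
adjoints, and hence it is diagonalizable.
\end{proof}

Let $\mu$ be a dominant weight and $y=uq^{-\mu}$. For
$\al\in\Delta_+$ and $k>0$ we have
\[
|y^\al|=q^{-(\mu,\al)}\ge1>q_\al^{2k},\qquad
|(yq^{2\mu})^\al|=q^{(\mu,\al)}\le1<q_\al^{-2k}.
\]
So $y$ is dominant, and no other weight is linked to $\mu$. By Lemma
\ref{minimal} and Theorems \ref{main1} and \ref{main2}, the map
$Q\mapsto\Lambda(y,Q)$ is a bijection from the admissible tuples of
weight $\mu$ to the eigenvalues on $U_\mu$, and every eigenspace is a
line. By Lemma \ref{herm}, these lines span $U_\mu$. For the remaining
weights, the simplicity of the spectrum follows from Proposition
\ref{sym}. This completes the proof of Theorem \ref{main3}.

\end{document}
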